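# Anti-self-dual metrics from hyperbolic knots and links, without blow-ups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A metric on an oriented 4-manifold is *anti-self-dual* (ASD) if $W_+=0$. Every closed oriented 4-manifold admits such a metric after an uncontrolled number of blow-ups [T1]. The known simply connected examples with $b_+>0$ and explicit topology include:

- the K3 surface;
- $jK3\#k\overline{\mathbb{CP}}{}^2$ for $k\ge 2j+1$, due to Donaldson–Friedman [DF];
- $j\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2$ for $k\ge10j$, due to Rollin–Singer [RS], improving LeBrun [L].

Taubes [T3] associated to a knot $K\subset S^3$ a manifold $X_K$ homeomorphic to $3\mathbb{CP}^2\#19\overline{\mathbb{CP}}{}^2$. For hyperbolic $K$ he constructed ASD metrics on $X_K\#n\overline{\mathbb{CP}}{}^2$ when $n\ge N(K)$. His threshold is at least 4, is bounded in terms of the volume of $S^3\setminus K$, and equals 4 for two-bridge knots. I know of no later improvement. Apart from K3, all these examples have $b_-\ge7b_+$.

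Say that a closed 4-manifold *degenerates to $K$* if it has a sequence of ASD metrics, with fixed volume and bounded $\int|\mathrm{Rm}|^2$, that converges in the pointed $C^\infty$ sense to the product of the hyperbolic manifold $S^3\setminus K$ and a circle of length $2\pi$.

**Theorem A.** *For every hyperbolic knot $K$ and every $n\ge0$, the manifold $X_K\#n\overline{\mathbb{CP}}{}^2$ admits ASD metrics and degenerates to $K$.*

So the threshold is $0$ for every hyperbolic knot. The method gives more. Let $E(m)$ be the simply connected relatively minimal elliptic surface with a section and Euler characteristic $12m$.

**Theorem B.** *Let $m\ge2$.*

1. *For every $n\ge0$, some smooth manifold homeomorphic to $(2m-1)\mathbb{CP}^2\#(10m-1+n)\overline{\mathbb{CP}}{}^2$ admits an ASD metric.*
2. *Infinitely many pairwise non-diffeomorphic manifolds homeomorphic to $E(2m)$ admit ASD metrics.*

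Part 1 realizes every pair $(b_+,b_-)$ with $b_+\ge3$ odd and $b_-\ge5b_++4$. To my knowledge, part 2 gives the first closed simply connected spin ASD manifolds other than $S^4$ and K3. It also appears to give the first infinite family of ASD smooth structures on one such manifold.

**Theorem C.** *The standard smooth manifold $7\mathbb{CP}^2\#59\overline{\mathbb{CP}}{}^2$ degenerates to every hyperbolic knot.*

Taubes observed that his examples give either infinitely many smooth structures, or one manifold with infinitely many topologically distinct limits. Theorems B and C show that both phenomena occur. I do not determine whether $X_K$ itself is standard.

We make Taubes's conformally flat orbifold symmetric (§3). Group cohomology then shows that its invariant obstruction space has dimension at most one (§4). Rotating the Eguchi–Hanson spaces that resolve the orbifold cancels this obstruction, provided its Laplacian is nonzero at a singular point (§5). That Laplacian is exponentially small, and §6 shows that it can be made nonzero.

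## 2. Preliminaries

Let $D_\pm$ be the linearization of $W_\pm$, and put $D=D_++D_-$. Regard Weyl tensors as $(1,3)$-tensors. Their $L^2$ inner product is then conformally invariant, and so is $\mathcal H_\pm=\ker D_\pm^*\cap L^2$ when $W_\pm=0$.

On flat space, view a section $\Psi$ of $S^2_0\Lambda^+$ as a $\Lambda^+$-valued self-dual 2-form, and identify $S^2_0T^*$ with $\Lambda^+\otimes\Lambda^-$. Up to nonzero constants,
$$D_+^*\Psi=d^-d^*\Psi,\qquad D_+D_+^*=\Delta^2,\qquad\text{where }\Delta=\textstyle\sum\partial_i^2. \tag{2.1}$$
In particular $D_+^*$ has injective symbol. If $D_+^*\Psi=0$, then $d^*\Psi$ is harmonic, so
$$\Delta\Psi\text{ is a closed }\Lambda^+\text{-valued 2-form.} \tag{2.2}$$

A *bubble of order $\tau\ge2$* is a complete ASD manifold with $\mathcal H_+=0$ and one end, asymptotic to $\mathbb R^4$ or $\mathbb R^4/\pm1$ at the rate $O(|x|^{-\tau})$, with the corresponding derivative bounds. We use four known facts.

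**(F1)** [GG; see also CD]. On a conformally flat 4-manifold, the local system $\mathfrak g\cong\mathfrak{so}(5,1)$ of conformal Killing fields has a fine resolution
$$T\to S^2_0T^*\xrightarrow{D}S^2_0\Lambda^+\oplus S^2_0\Lambda^-\xrightarrow{B}S^2_0T^*\to T,\qquad B(U_+,U_-)=D_+^*U_+-D_-^*U_-.$$

**(F2)** [Fl; AV, §1.1]. The equation $D_+^*\Psi=0$ has no nonzero bounded solution on $\mathbb R\times S^3$.

**(F3)** [KS, §8; LM]. The Eguchi–Hanson space and the Burns metric on $\overline{\mathbb{CP}}{}^2\setminus\mathrm{pt}$ are $U(2)$-invariant bubbles, of orders 4 and 2.

**(F4)** [Ga; Ka]. For a finite-volume hyperbolic 3-manifold $M$, a class in $H^1(\pi_1M;\mathfrak{sl}_2\mathbb C)$ that vanishes on every cyclic parabolic subgroup is zero.

**Lemma 2.1.** *On a closed conformally flat 4-manifold:*

1. *$\mathcal H_+\oplus\mathcal H_-$ injects naturally into the second cohomology with coefficients in $\mathfrak g$.*
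2. *If $BU=0$ and $\Psi$ is the orthogonal projection of $U_+$ to $\mathcal H_+$, then $\|U_+-\Psi\|_{L^2}\le\|U_-\|_{L^2}$.*

*Proof.* The space in part 1 lies in $\ker B$ and is orthogonal to $\operatorname{im}D$.

For part 2, ellipticity of $D_+D_+^*$ gives $U_+=\Psi+D_+h$. Since $BD=0$, we have $\|D_+h\|=\|D_-h\|$. Hence
$$\|D_+h\|^2=\langle U_+,D_+h\rangle=\langle U_-,D_-h\rangle\le\|U_-\|\,\|D_+h\|.\qquad\square$$

## 3. Symmetric conformally flat orbifolds

Let $M$ be the complement of a hyperbolic link in $S^3$, let $m\ge2$, and let $H$ be a finite group of orientation-preserving isometries of $M$. A cusp has the form
$$T\times[1,\infty),\qquad T=\mathbb C/\Gamma_0,\qquad g_M=r^{-2}(|dz|^2+dr^2).$$
We consider two cases.

- **(I)** The link is a knot, $m=2$, and $H=1$.
- **(II)** $H$ is transitive on cusps, and the stabilizer of a cusp is generated by an involution $\sigma$ acting as $z\mapsto-z$. We use $H$ to transport coordinates to the other cusps.

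The product $N=M\times\mathbb R/2\pi(m-1)\mathbb Z$ is conformally flat. Let $\theta$ be its circle coordinate. On a cusp,
$$r^2g_N=|dz|^2+|dw|^2,\qquad w=re^{i\theta}, \tag{3.1}$$
where $w$ is a local coordinate on the flat cone of angle $2\pi(m-1)$. Orient $N$ by the complex coordinates $(z,w)$.

Let $P$ be the regular $2m$-gon in this cone, centred at the apex, with one side having midpoint $w=R\gg1$. Each side subtends the angle $\alpha=\pi(m-1)/m$, and the interior angles are $\pi/m$. Truncate each cusp of $N$ along $T\times\partial P$.

Fix $a\in T$, with $a=0$ in case (II). Take two copies of the truncated manifold. Glue each face $T\times(\text{side})$ to the same face of the other copy by
$$(z,w)\mapsto(2a-z,\,2q-w),\qquad q=\text{the midpoint of the side}.$$
Exactly $2m$ corners meet at each vertex. Their angles sum to $2\pi$, and the composite map on $T$ is the identity. So the result is a closed conformally flat manifold $\widetilde O$.

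The group $G=\langle\iota\rangle\times\langle\rho\rangle\times H$ acts on $\widetilde O$. Here $\iota$ exchanges the two copies, and $\rho$ is the rotation $\theta\mapsto\theta+\alpha$ on each. Put $O=\widetilde O/\iota$ and $Q=G/\langle\iota\rangle$. The orbifold $O$ has four singular points of type $\mathbb R^4/\pm1$ over each midpoint.

Each flat piece of $\widetilde O$ is $T\times\Sigma$, where $\Sigma$ is a surface of genus $m-1$ with two discs removed. The map $\iota$ acts by inversion on $T$ and by the hyperelliptic involution on $\Sigma$. This is the Kummer description of $E(m)$ [GS]. Resolving $O$ by Eguchi–Hanson spaces therefore gives
$$X_m(M)=(M\times S^1)\cup\bigsqcup_{\text{cusps}}E(m)^\circ. \tag{3.2}$$
Here $E(m)^\circ$ is the exterior of a regular fibre, the fibre is glued to the cusp torus, and its meridian is glued to $S^1$.

In case (I), the flat piece is $T\times\mathbb C/2R(1+i)\mathbb Z[i]$ with the discs about $w=0$ and $w=2R$ removed, and $\iota(z,w)=(2a-z,2R-w)$. This is the construction of [T3, §2] with a different choice of discs and a translation in the gluing map. These changes are isotopies, so $X_2(S^3\setminus K)\cong X_K$.

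For a knot, $Q$ acts through $z\mapsto2a-z$ on the torus in $O$ lying over the vertices of $P$. Thus:

**(3.3)** *For a knot, this torus has $Q$-invariant subsets of every finite cardinality.*

All point stabilizers in the flat region act through $U(2)$ in the coordinates $(z,w)$.

## 4. The invariant obstruction space

**Proposition 4.1.** *The space $\mathcal H_+(O)^Q=\mathcal H_+(\widetilde O)^G$ has dimension at most 1 in case (I), and is zero in case (II).*

*Proof.* Put $h^i=\dim H^i(\widetilde O;\mathfrak g)^G$ and $e=\sum(-1)^ih^i$. The reflection $\theta\mapsto-\theta$ reverses orientation and normalizes $G$. So Lemma 2.1 gives $2\dim\mathcal H_+^G\le h^2$. Poincaré duality gives $h^2\le e+2h^1$. It suffices to prove
$$\text{(I)}\quad e=-4,\ h^1\le3;\qquad\qquad\text{(II)}\quad e=-2,\ h^1\le1.$$

**Step 1: the Euler characteristic.** By the Lefschetz formula,
$$e=\frac1{|G|}\sum_{\gamma\in G}\ \sum_{C\in\pi_0(\mathrm{Fix}\,\gamma)}\chi(C)\operatorname{tr}(\gamma|\mathfrak g_C).$$
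The fixed sets in the hyperbolic pieces and in the separating 3-tori carry free circle actions, so they contribute zero. We may therefore sum over the stabilizer of one flat piece $T\times\Sigma$. This group has order $4m$ in case (I) and $8m$ in case (II).

Elements acting trivially on $T$ contribute zero. The others are $\iota\rho^j$ and, in case (II), $\sigma\rho^j$. Each fixes four points of $T$. At a fixed point it is a rotation through angles $(\pi,\vartheta)$. Its trace on $\mathfrak g=2\mathbb R^4\oplus\mathfrak{so}(4)\oplus\mathbb R$ is
$$2(-2+2\cos\vartheta)+(2-4\cos\vartheta)+1=-1.$$
Since $\Sigma/\langle\rho\rangle$ is an annulus and $\Sigma/\langle\iota,\rho\rangle$ is a disc,
$$\sum_j\chi(\Sigma^{\rho^j})=0,\qquad\sum_j\chi(\Sigma^{\iota\rho^j})=4m.$$
The total contribution is $-16m$, which gives the stated values of $e$.

**Step 2: normalizing a cocycle.** We have $h^1=\dim H^1(\Pi;\mathfrak g)$, where $\Pi=\pi_1^{\rm orb}(\widetilde O/G)$. By van Kampen's theorem, $\Pi$ is generated by
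$$\Gamma=\pi_1^{\rm orb}(M/H)\times\mathbb Z\rho$$
and the half-turn $s$ about one midpoint. Shifting $z$, we may write $s(z,w)=(-z,2R-w)$. The element $s$ inverts $\Gamma_0$, and $s^2=(s\rho)^{2m}=1$. In case (II), it commutes with $\sigma$.

Split $\mathfrak g=\mathfrak g_0\oplus\mathfrak g_1$ into the $\pm1$ eigenspaces of $w\mapsto-w$. Then
$$\mathfrak g_0=\mathfrak{sl}_2\mathbb C\oplus\mathbb R\partial_\theta,\qquad\mathfrak g_1=\mathbb R^{3,1}\otimes\mathbb R^2.$$
The central element $\rho\in\Gamma$ has eigenvalues $e^{\pm i\alpha}\ne1$ on $\mathfrak g_1$, so $H^1(\Gamma;\mathfrak g_1)=0$. Given a cocycle $u$ on $\Pi$, we may thus assume that $u|_\Gamma=u'+u''\partial_\theta$ takes values in $\mathfrak g_0$.

**Step 3: restriction to $M$.** The class $[u]\in H^1(\Gamma_0;\mathfrak g)$ is fixed by $s$. Write $s$ as $-1$ followed by translation by $v=(0,2R)$, and put $u_1=(-1)_*[u]$. Translation acts by $\exp(-\operatorname{ad}v)$. Moreover $(\operatorname{ad}v)^3=0$, and $\operatorname{ad}v$ exchanges $\mathfrak g_0$ and $\mathfrak g_1$. Comparing components in
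$$[u]=u_1-[v,u_1]+\tfrac12[v,[v,u_1]]$$
gives $[v,u_1]=0$, and then $u_1=[u]$. Since $-1$ inverts $\Gamma_0$ and fixes $\partial_\theta$, it follows that $u''|_{\Gamma_0}=0$.

For $\lambda\in\Gamma_0$, let $c(\lambda)$ be the coefficient of $z^2\partial_z$ in $u'(\lambda)$. The cocycle relation for commuting elements gives $\lambda c(\lambda')=\lambda'c(\lambda)$. So $c(\lambda)=c\lambda$ for a constant $c$.

Write $\xi_b=2\langle b,x\rangle x-|x|^2b$ for the special conformal fields on $\mathbb R^4=\mathbb C_z\oplus\mathbb C_w$. The quadratic part of $u(\lambda)$ is $\xi_b$ with $b=\overline{c\lambda}\in\mathbb C_z$. Hence the linear part of $[v,u(\lambda)]$ is the infinitesimal rotation $2\,\overline{c\lambda}\wedge v$.

On the other hand, the linear part of a $\mathfrak g_1$-valued coboundary is $\lambda\wedge b'$, with $b'\in\mathbb C_w$ fixed. Since $[v,u]$ is a coboundary, the antilinear map $\lambda\mapsto\overline{c\lambda}$ is a real multiple of the identity. Thus $c=0$.

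For $\lambda\ne0$, the image of $\lambda-1$ on $\mathfrak{sl}_2\mathbb C$ is spanned by $\partial_z$ and $z\partial_z$. So $u'$ is a coboundary on each cyclic parabolic subgroup. By (F4), it is a coboundary on $\pi_1M$. Also $u''|_{\pi_1M}=0$, because meridians generate $H_1(M)$.

Restriction to a subgroup of finite index is injective on real cohomology. We may therefore assume that $u=0$ on $\pi_1^{\rm orb}(M/H)$. Then $u(\rho)\in\mathfrak g_0^{\pi_1M}=\mathbb R\partial_\theta$.

**Step 4: the remaining generators.** Since $s$ normalizes $\Gamma_0$,
$$u(s)\in\mathfrak g^{\Gamma_0}=\mathbb R^4\oplus\mathbb R\partial_\theta,$$
where $\mathbb R^4$ denotes the translations. Both $s$ and $\rho$ act trivially on $\mathfrak g^{\Gamma_0}/\mathbb R^4$. The relations $s^2=(s\rho)^{2m}=1$ therefore force $u(s)\in\mathbb R^4$ and $u(\rho)=0$.

In case (II), $u(s)$ is also $\sigma$-invariant, so it lies in $\mathbb C_w$. Finally, the coboundary of $\partial_\theta$ vanishes on $\Gamma$ and takes a nonzero value in $\mathbb C_w$ on $s$. Thus $h^1\le4-1$ in case (I), and $h^1\le2-1$ in case (II). $\square$

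## 5. Gluing

The analysis in this section follows [Fl, T1, KS]. The idea of cancelling an obstruction by rotating a bubble comes from [DF].

Choose a $Q$-invariant metric $g_0$ in the conformal class of $O$. Let $S$ be a finite invariant set containing the singular points. Assume that $g_0$ is a constant multiple of (3.1) near $S$. After rescaling, use disjoint flat charts $|x|\le2$ about the points of $S$.

Choose bubbles $Y_p$ of orders $\tau_p$, and scales $\varepsilon_p$, equivariantly for $p\in S$. Insert the rescaled bubbles using the metric
$$g_\varepsilon=g_0+\chi\,(g_{Y_p,\varepsilon_p}-g_0),$$
where $\chi$ is a radial cutoff, equal to 1 for $|x|\le1$ and to 0 for $|x|\ge2$.

Let $\varrho$ be an invariant positive weight. It equals $|x|$ on the necks, is fixed away from the charts, and is $\varepsilon_p$ times a fixed function on the compact part of $Y_p$. The metrics $\hat g=\varrho^{-2}g_\varepsilon$ have long cylindrical necks and uniformly bounded geometry. All norms in this section refer to $\hat g$. The tensor $W_+(\hat g)$ is supported in the annuli $1\le|x|\le2$, and it is $O(\delta)$ with all derivatives, where $\delta=\sum\varepsilon_p^{\tau_p}$.

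**Proposition 5.1.** *Fix $k\ge3$, and suppose that one of the following holds.*

**(a)** *$\mathcal H_+(O)^Q=0$.*

**(b)** *$\mathcal H_+(O)^Q=\mathbb R\Psi$, and $\Delta\Psi(p)\ne0$ at a singular point $p$ with trivial stabilizer in $Q$. The bubbles along the orbit of $p$ are Eguchi–Hanson spaces of scale $\varepsilon$, and all other scales are $\varepsilon^3$.*

*Then, for all sufficiently small scales, there is a smooth ASD metric $\hat g+h$ with $\|h\|_{L^2_{k+2}}\le C\delta$. In case (b), the bubbles along the orbit of $p$ must be suitably rotated.*

*Proof.* Project $W_+(\hat g+h)$ to the fixed bundle $S^2_0\Lambda^+_{\hat g}$, and call the result $\mathcal W(h)$. For small $h$, it vanishes exactly when $\hat g+h$ is ASD. Let $\mathcal D$ be the linearization of $\mathcal W$ at $0$.

In case (a), put $V=0$. In case (b), fix an invariant section $V$, supported away from the charts, with $\langle V,\Psi\rangle=1$.

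**The linear estimate.** We claim that, uniformly in small scales and in rotations,
$$\|u\|_{L^2_2}\le C\|\mathcal D^*u\|_{L^2}\qquad\text{for invariant }u\perp V. \tag{5.1}$$
On $\mathbb R\times S^3$, this estimate holds for all $u\in L^2_2$, by (F2), the Fourier transform, and injectivity of the symbol.

If (5.1) fails, local elliptic estimates give a sequence $u_j\perp V$, with scales tending to zero, that is bounded in $L^2_2$ and satisfies $\|u_j\|_{L^2}=1$ and $\|\mathcal D^*u_j\|_{L^2}\to0$. A subsequence converges weakly, on $O\setminus S$ and on each bubble, to $L^2$ solutions of $D_+^*u=0$. The limits on the bubbles vanish.

The limit on $O\setminus S$ solves the equation across $S$. Indeed, a cutoff at radius $t$ has second derivatives bounded in $L^2$, while the $L^2$ norm of $u$ on the ball of radius $t$ tends to zero. So this limit lies in $\mathcal H_+(O)^Q\cap V^\perp=0$.

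By Rellich's lemma, $u_j\to0$ in $L^2_1$ on compact subsets of all these pieces. Choose the compact sets so large that the remaining necks are close to exact cylinders. Cutting off and applying the cylinder estimate gives $\|u_j\|_{L^2}\to0$. This contradiction proves (5.1).

**The nonlinear equation.** By (5.1), the Lax–Milgram lemma and local elliptic estimates, the operator
$$(u,\lambda)\mapsto\mathcal D\mathcal D^*u-\lambda V,\qquad(V^\perp\cap L^2_{k+4})\oplus\mathbb R\to L^2_k,$$
has a uniformly bounded inverse on invariant sections. In case (a) we omit $\lambda$.

Sobolev multiplication holds with uniform constants. So the nonlinear part of $\mathcal W:L^2_{k+2}\to L^2_k$ has Lipschitz constant $O(t)$ on the ball of radius $t$. The contraction principle gives $h=\mathcal D^*u$ with
$$\mathcal W(h)=\lambda V,\qquad\|h\|_{L^2_{k+2}}\le C\delta.$$
The equation for $u$ is elliptic, so $h$ is smooth. The solution depends continuously on the rotations. This proves case (a).

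**The obstruction.** In case (b), cut off $\Psi$ at $|x|\sim\varepsilon_q$ near each $q\in S$, and project it to $S^2_0\Lambda^+_{\hat g}$. Call the result $\Psi_\varepsilon$.

In the cylindrical metric, $\Psi$ and its derivatives are $O(|x|^2)$. The metric differs from the cylinder by $O(\varepsilon_q^2|x|^{-2})$. Hence $\mathcal D^*\Psi_\varepsilon=O(\varepsilon_q^2)$ on a neck of length $O(|\log\varepsilon_q|)$, and $\|\mathcal D^*\Psi_\varepsilon\|_{L^2}\to0$. Since $\delta=O(\varepsilon^4)$,
$$\lambda=\langle W_+(\hat g),\Psi_\varepsilon\rangle+\langle h,\mathcal D^*\Psi_\varepsilon\rangle+O(\delta^2)=\langle W_+(\hat g),\Psi_\varepsilon\rangle+o(\varepsilon^4). \tag{5.2}$$

A rotation of the Eguchi–Hanson space is specified by a unit vector $\zeta\in\Lambda^+$. For the corresponding complex structure, its Kähler potential is $|x|^2-\frac12\varepsilon^4|x|^{-2}+O(\varepsilon^8|x|^{-6})$. So its metric is $g_0+\varepsilon^4h_\zeta+O(\varepsilon^8|x|^{-8})$, where $h_\zeta$ is a nonzero constant times
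$$d^-d^*\big(|x|^{-2}\,\zeta\otimes\zeta\big).$$

Use this formula to define $h_\zeta$ as a distribution on $\mathbb R^4$. The trace part of $\zeta\otimes\zeta$ contributes a trace-free Hessian, which $D_+$ annihilates. By (2.1),
$$D_+h_\zeta=c\,(\zeta\otimes\zeta)_0\,\Delta\delta_0,\qquad c\ne0,$$
where $\delta_0$ is the Dirac mass. Since $\langle D_+(\chi h_\zeta),\Psi\rangle=\langle\chi h_\zeta,D_+^*\Psi\rangle=0$, we get
$$\int_{1\le|x|\le2}\langle D_+(\chi h_\zeta),\Psi\rangle=-c\,\langle\Delta\Psi(p),\zeta\otimes\zeta\rangle.$$

All points in the orbit of $p$ contribute equally to (5.2), and the other points contribute $O(\varepsilon^6)$. Therefore
$$\lambda=c'\varepsilon^4\langle\Delta\Psi(p),\zeta\otimes\zeta\rangle+o(\varepsilon^4),\qquad c'\ne0.$$
A nonzero trace-free quadratic form takes both signs. By the intermediate value theorem, $\lambda=0$ for some rotation. $\square$

## 6. The Laplacian of the last obstruction

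**Proposition 6.1.** *In case (I), for every sufficiently large $R$ there are $a\in T$ and $\Psi\in\mathcal H_+(\widetilde O)^G$ such that $\Delta\Psi\ne0$ at the singular point $p=(a,R)$.*

We build an approximation to $\Psi$ from closed self-dual 2-forms on $N$. The forms in §6.2 and the operator $\mathcal S$ below appear, in three-dimensional notation, in [T3, §A3]. Constants in this section are independent of $R$ and $a$.

### 6.1. From 2-forms to Weyl tensors

For a 1-form $A$ on an open subset of $N$, put $F=dA$, $\nu=d\theta$ and $h=A\otimes\nu+\nu\otimes A$. Since $\nu$ is parallel, the linearized curvature of $h$ is
$$\pm\tfrac12\big(\nu_b\nabla_aF_{cd}-\nu_a\nabla_bF_{cd}+\nu_d\nabla_cF_{ab}-\nu_c\nabla_dF_{ab}\big),$$
plus terms of order zero in $A$. The terms of order zero in $Dh$ define an $SO(3)$-equivariant map $\mathbb R^3\oplus\mathbb R\to 2S^2_0\mathbb R^3$, so they vanish.

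Identify $\Lambda^\pm$ with $T^*M$ by contraction with $\partial_\theta$. The formula shows that $D_\pm h$ is a nonzero constant times the symmetric trace-free part of $\nabla^M(i_{\partial_\theta}F^\pm)$. Thus, for a fixed multiple $h(A)$ of $h$, and self-dual $F=dA$,
$$Dh(A)=\mathcal S(F):=\operatorname{sym}\nabla^M(i_{\partial_\theta}F)\in S^2_0\Lambda^+.$$
The trace vanishes because $dF=0$. By (F1), $D_+^*\mathcal S(F)=0$ for every closed self-dual $F$.

On the cusp, use the flat metric (3.1), with Kähler form $\omega$. Write a complex closed self-dual form as
$$F=\phi\,\omega+\psi\,dw\wedge dz+\tilde\psi\,d\bar w\wedge d\bar z.$$
Its components are harmonic functions. The equation $dF=0$ includes
$$\tfrac i2\partial_w\phi=-\partial_{\bar z}\psi,\qquad\tfrac i2\partial_{\bar w}\phi=\partial_z\tilde\psi. \tag{6.1}$$
If $F$ is $T$-invariant, then $\phi$ is constant, $\psi$ is holomorphic, and $\tilde\psi$ is antiholomorphic. For a Fourier mode $F_ke^{ik\cdot z}$ with $k\ne0$, equation (6.1) shows that $\phi_k$ determines $F_k$ and that $|\nabla_w\phi_k|\le C|k||F_k|$.

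We need two formulas for $\mathcal S$ in the flat metric. First, $i_{\partial_\theta}(w^{n-1}dw\wedge dz)=iw^ndz$, and $r^{-2}dz$ is a Killing 1-form on the cusp of $M$. For holomorphic $\psi(w)$, this gives
$$\mathcal S(\psi\,dw\wedge dz)=-(w\psi'+3\psi)\,\operatorname{sym}\big(\omega\otimes(dw\wedge dz)\big). \tag{6.2}$$

Second, $r\partial_r$ is a unit geodesic field on the cusp of $M$, and $(i_{\partial_\theta}F)(r\partial_r)=-r^2\phi$. So the $\omega\otimes\omega$ coefficient of $\mathcal S(F)$ is $-(r\partial_r+2)\phi$. As $\phi$ is harmonic, the corresponding coefficient of $\Delta\mathcal S(F)$ is $2\Delta_z\phi$.

By (2.2), the $\omega$-component of $\Delta\mathcal S(F)$ is itself a closed self-dual form. Applying (6.1) to it gives, for $k\ne0$,
$$|\phi_k(w)|+|\nabla_w\phi_k(w)|\le C_k\max_{z\in T}|\Delta\mathcal S(F)(z,w)|. \tag{6.3}$$

### 6.2. Closed self-dual forms on $N$

On the cusp, write $F=F^{\rm av}+F^\perp$, where $F^{\rm av}$ is the average over $T$. A form has *weight $n$* if its Lie derivative along $\partial_\theta$ is $in$ times itself.

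**Lemma 6.2.** *For $n=0,4,8,\dots$ there are closed self-dual forms $F_n$ on $N$, of weight $n$ and with $F_0$ real, such that for $r\ge2$,*
$$F_0^{\rm av}=\operatorname{Re}(\kappa w^{-1}dw\wedge dz),\qquad F_n^{\rm av}=w^{n-1}dw\wedge dz+s_n\bar w^{-n-1}d\bar w\wedge d\bar z\quad(n>0).$$
*Here $\kappa\ne0$, $F_0^\perp\ne0$, $|s_n|\le C^n$, and $\|F_n^\perp\|_{L^2(r\ge2)}\le C^{n+1}$.*

*Proof.* Let $n>0$. Put $\eta=d(\chi_1w^ndz/n)$, where $\chi_1(r)$ vanishes near $r=1$ and equals 1 for $r\ge2$. Then $\eta^-$ has compact support and $L^2$ norm at most $C^n$.

An $L^2$ harmonic form $\gamma$ of weight $n$ equals $d(i_{\partial_\theta}\gamma)/(in)$. This primitive is in $L^2$ and $N$ is complete, so $\gamma=0$. The Hodge decomposition therefore gives $\eta^-=\xi-*\xi$, with $\xi\in\overline{dC_c^\infty}$ of weight $n$ and $\|\xi\|\le C^n$.

Put $F_n=\eta-2\xi$, which is closed and self-dual. On the cusp, the only $T$-invariant closed self-dual $L^2$ forms of weight $n$ are the multiples of $\bar w^{-n-1}d\bar w\wedge d\bar z$. The claims for $n>0$ follow.

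For $n=0$, represent a nonzero class in $H^1(M;\mathbb R)$ by a form $j_0$ that restricts on the cusp to a constant 1-form on $T$. This constant form is nonzero. The function $d^*j_0$ has compact support and integral zero, so it equals $d^*\gamma$ for a compactly supported 1-form $\gamma$.

Subtract from $j_0$ the projection of $\gamma$ to $\overline{dC_c^\infty}$. This gives a harmonic form $j$ with $j-j_0\in L^2$. Let $F_0$ be the self-dual form with $i_{\partial_\theta}F_0=j$; it is closed. Its average is as stated, because no nonzero $T$-invariant closed self-dual form of weight zero is in $L^2$ on the cusp.

If $F_0^\perp=0$, then by analyticity the lift of $j$ is a constant form on the whole upper half-space. Its norm is then a nonzero multiple of the height $r$. This is impossible, since $r$ is not $\pi_1M$-invariant. $\square$

### 6.3. Matching the averages

Let $\mathcal E$ be the unique meromorphic function with simple poles exactly at $2\mathbb Z[i]$, residue 1 at $0$, and
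$$\mathcal E(w+2)=\mathcal E(w+2i)=-\mathcal E(w).$$
Uniqueness gives $i\mathcal E(iw)=\mathcal E(w)$. Hence $\mathcal E=\sum_{n=0,4,\dots}b_nw^{n-1}$, with $b_0=1$ and $|b_n|\le C2^{-n}$.

*Every $b_n$ is nonzero.* Indeed, $\mathcal E''-2\mathcal E^3$ is entire and antiperiodic, so it vanishes. For $n\ge8$, this gives
$$\big((n-1)(n-2)-6\big)b_n=2\sum_{\substack{i+j+l=n\\ i,j,l<n}}b_ib_jb_l.$$
By induction, $b_n$ is a positive multiple of $b_4^{n/4}$. Finally, $b_4\ne0$ because $\mathcal E\ne1/w$.

In the following sums, $n$ and $l$ run over the positive multiples of 4. Consider
$$F=F_0+\operatorname{Re}\sum c_nF_n.$$
By (6.2), $\mathcal S(F^{\rm av})=-\operatorname{Re}\big(f\operatorname{sym}(\omega\otimes(dw\wedge dz))\big)$, where
$$f=\frac{2\kappa}w+\sum\Big((n+2)c_nw^{n-1}+(2-n)\overline{s_nc_n}\,w^{-n-1}\Big).$$
Put $\mathcal E_R(w)=R^{-1}\mathcal E(w/R)$. We choose the $c_n$ so that
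$$f=2\kappa\,\mathcal E_R+\sum(2-n)\overline{s_nc_n}\;\mathcal E_R^{(n)}/n!. \tag{6.4}$$

The principal parts agree automatically. In terms of $y_l=R^lc_l$, the remaining equations are
$$(l+2)y_l=2\kappa b_l+\sum_n(2-n)\bar s_nR^{-2n}\binom{l+n-1}{n}b_{l+n}\bar y_n.$$
Use the norm $\sum|y_l|(3/2)^l$. We have
$$\sum_l\binom{l+n-1}{n}2^{-l-n}(3/2)^l\le3\cdot2^n,$$
so the real-linear operator on the right has norm $O(R^{-8})$. For large $R$ there is therefore a solution, and it satisfies
$$|c_n|\le C\Big(\frac2{3R}\Big)^n,\qquad\lim_{R\to\infty}R^nc_n=\frac{2\kappa b_n}{n+2}\ne0. \tag{6.5}$$

The series for $F$ converges smoothly on the part of $N$ where $r<3R/2$, which contains the square $P$. The series for $F^\perp$ converges on the whole region $r\ge2$, with bounded $L^2$ norm.

By (6.4), $f(2q-w)=f(w)$ for each midpoint $q$. Thus the two copies of $\mathcal S(F^{\rm av})$ fit together across the faces. They define a smooth $G$-invariant solution $U^{\rm av}$ of $D_+^*U^{\rm av}=0$ on the flat part of $\widetilde O$.

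### 6.4. A lower bound

Let $\mu>0$ be the least value of $|k|$ among the modes occurring in any $F_n^\perp$. It exists because $F_0^\perp\ne0$.

An $L^2$ harmonic function on the cusp with frequencies $k\ne0$ and $n$ is a multiple of $\mathcal K_{|n|}(|k|r)e^{in\theta+ik\cdot z}$, where $\mathcal K_n$ is the modified Bessel function. The function $e^t\mathcal K_n(t)$ is decreasing and asymptotic to $\sqrt{\pi/2t}$. Together with interior estimates, this gives
$$|\nabla^jF^\perp|\le C_j\,re^{-\mu r}\qquad(r\ge3). \tag{6.6}$$

Let $n_0\ge0$ be the least index for which $F_{n_0}$ has a nonzero mode with $|k|=\mu$, and fix such a $k$. For the form $F$, write
$$\phi_k=\sum_{n\in4\mathbb Z,\ |n|\ge n_0}\gamma_n\,\mathcal K_{|n|}(\mu r)e^{in\theta}.$$
By (6.5), $|\gamma_{n_0}|\ge cR^{-n_0}$ with $c>0$.

At $r=R$, a term with $|n|>n_0$ is at most $(C/R)^{|n|}e^{-\mu R}$. This follows from (6.5), Lemma 6.2 and the monotonicity of $e^t\mathcal K_n(t)$. So these terms contribute $O(R^{-n_0-4}e^{-\mu R})$ to both $\phi_k$ and $\partial_\theta\phi_k$.

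The terms $n=\pm n_0$ cannot cancel in both the value and the $\theta$-derivative. Hence, at $w=R$,
$$|\phi_k|+|\partial_\theta\phi_k|\ge cR^{-n_0-1/2}e^{-\mu R}.$$
The form $F$ does not depend on $a$. By (6.3), we can therefore choose $a\in T$ so that
$$|\Delta\mathcal S(F^\perp)(a,R)|\ge cR^{-n_0-2}e^{-\mu R}. \tag{6.7}$$

### 6.5. Proof of Proposition 6.1

Cartan's formula gives $F^\perp=dA$, where
$$A=-i\sum_{k\ne0}|k|^{-2}e^{ik\cdot z}\,i_kF_k.$$
In this formula $F_k$ denotes the Fourier coefficient along $T$, and $i_k$ is contraction with the constant vector $k$. The form $A$ is real and $\rho$-invariant, and it satisfies the bounds (6.6).

Let $\beta(r)$ be a cutoff, equal to 1 for $r\le6R/5$ and to 0 for $r\ge7R/5$. Since $7/5<\sqrt2$, the region $r\le7R/5$ of $N$ embeds conformally in $\widetilde O$, extending the first copy. On the flat part of $\widetilde O$, at distance at least 3 from both centres, set
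$$U=U^{\rm av}+Dh(\beta A)+\iota^*Dh(\beta A).$$
Where $3\le r\le4$ in either copy, this equals $\mathcal S(F)$. So it extends over both hyperbolic pieces.

The result is $G$-invariant and satisfies $BU=0$. Its component $U_-$ is supported where one of the cutoffs varies. By (6.6),
$$\|U_-\|_{L^2}\le R^Ce^{-6\mu R/5}.$$

Let $\Psi\in\mathcal H_+^G$ be the projection of $U_+$. By Lemma 2.1, $\|U_+-\Psi\|_{L^2}$ satisfies the same bound. On a ball of fixed size about $p=(a,R)$, both cutoffs equal 1, so $D_+^*(U_+-\Psi)=0$ there. Interior estimates then give the same bound in $C^2$ at $p$.

Finally, $\Delta U^{\rm av}=0$ because $f$ is holomorphic, and $\iota$ acts trivially on Weyl tensors at $p$. Therefore
$$\Delta\Psi(p)=2\Delta\mathcal S(F^\perp)(a,R)+O(R^Ce^{-6\mu R/5}).$$
By (6.7), this is nonzero for large $R$. $\square$

## 7. Proofs of the theorems

### Theorem A

Use case (I), with $R$ large and $a$ given by Proposition 6.1. By Proposition 4.1, $\mathcal H_+(O)^Q=\mathbb R\Psi$. The group $Q=\mathbb Z/4$ permutes the four sides cyclically, so it acts freely on the 16 singular points.

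Insert Eguchi–Hanson spaces at these points. Insert Burns metrics at an invariant set of $n$ smooth points given by (3.3). Proposition 5.1(b) gives ASD metrics $\varrho^2(\hat g+h)$ on $X_K\#n\overline{\mathbb{CP}}{}^2$.

For the degeneration, fix a positive function $\varphi$ with $\varphi(t)=1/t$ for $t\le1/2$ and $\varphi$ constant for $t\ge3/4$. Choose $g_0$ to equal $g_N$ away from the cusp and
$$R^{-2}\varphi(r/R)^2(|dz|^2+|dw|^2)$$
on the cusp. Then $g_0=g_N$ where $r\le R/2$. The remaining region has bounded curvature and volume $O(R^{-2})$.

Fix $R$ and let $\varepsilon\to0$. Away from $S$, the ASD metrics converge to $g_0$ in any prescribed $C^k$ norm. Their volumes converge to that of $g_0$.

The derivatives of $\log\varrho$ are bounded in $\hat g$, so $h$ changes the $L^2$ norm of the curvature by $O(\|h\|_{L^2_2})$. Hence $\int|\mathrm{Rm}|^2$ tends to its value on $(O,g_0)$ plus the finite contributions of the bubbles. This sum is bounded independently of $R$.

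Take a diagonal sequence with $R\to\infty$. Rescaling by constants that tend to 1 makes all the volumes equal to $\operatorname{vol}N$. $\square$

### Theorem C

The manifold $Z=\mathbb{CP}^2\#10\overline{\mathbb{CP}}{}^2$ has a scalar-flat Kähler, hence ASD, metric with $\mathcal H_+=0$ [RS, LS]. Conformal inversion at a point turns it into a bubble of order 2. Its $L^2$ kernel remains zero, by the removable singularity argument in §5.

Repeat the preceding proof with copies of this bubble at a free $Q$-orbit in the flat region. It shows that $X_K\#4Z$ degenerates to $K$.

Let $X_0$ be Taubes's manifold for the unknot. It is diffeomorphic to $3\mathbb{CP}^2\#19\overline{\mathbb{CP}}{}^2$ [T3, §2b]. The manifold $X_K$ is obtained from $X_0$ by knot surgery along a square-zero torus, whose exterior $E(2)^\circ$ is simply connected. By [B, Theorem 1], such a surgery on a simply connected non-spin manifold does not change its diffeomorphism type after connected sum with $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. Therefore
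$$X_K\#4Z\cong X_0\#4Z\cong7\mathbb{CP}^2\#59\overline{\mathbb{CP}}{}^2.\qquad\square$$

### Theorem B

In case (II), choose all bubbles compatibly with the complex coordinates $(z,w)$. Propositions 4.1 and 5.1(a) then give ASD metrics on $X_m(M)$. For a knot, (3.3) gives them on all its blow-ups as well.

The piece $E(m)^\circ$ is simply connected, and meridians normally generate $\pi_1M$. So $X_m(M)$ is simply connected. If $M$ has $c$ cusps, then (3.2) gives Euler characteristic $12mc$ and signature $-8mc$.

We also recall that every essential simple closed curve in the boundary fibre is a vanishing cycle. It therefore bounds a disc in $E(m)^\circ$ with framing $-1$ relative to the fibre [GS].

**Part 1.** Take the figure-eight knot, with $H$ generated by a strong inversion. A Seifert surface, capped by a vanishing disc, has square $-1$. So the intersection form is odd, and Freedman's theorem [Fr] gives the stated homeomorphism type.

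**Part 2.** Let $J_p$ be the two-component two-bridge link $b(p,3)$, where $p>0$ and $p\equiv10\pmod{12}$. It is not a torus link, so its complement $M_p$ is hyperbolic [M].

The Klein four-group of symmetries of the four-punctured bridge sphere extends over both rational tangles. It is transitive on the components, and the stabilizer of a component is generated by a strong inversion. By Mostow rigidity it acts by isometries, so case (II) applies.

Let $\Delta_p$ be the two-variable Alexander polynomial. The determinant of $J_p$ is $p$, so $|\Delta_p(-1,-1)|=p/2$. This number is odd. Hence the linking number $\pm\Delta_p(1,1)$ is odd.

*The manifold $X_m(M_p)$ is spin.* The piece $E(m)^\circ$ is spin, because $w_2(E(m))$ is dual to a multiple of the fibre. The vanishing discs show that the associated quadratic form on the fibre equals 1 on every primitive class.

On $M_p$, twist the spin structure of $S^3$ by the class taking the value 1 on both meridians. Since the linking number is odd, the quadratic form on each boundary torus equals 1 on both the meridian and the longitude. The two copies of $E(m)^\circ$ induce the same spin structure on the circle factor. So the spin structures glue, and by [Fr], $X_m(M_p)$ is homeomorphic to $E(2m)$.

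*There are infinitely many smooth structures.* We have $H_3(E(m)^\circ,\partial)\cong H^1(E(m)^\circ)=0$. Therefore $H_2(M_p\times S^1)$ injects into $H_2(X_m(M_p))$. In particular, the fibre class $t_0$ and the classes $t_1,t_2$ of $\text{meridian}\times S^1$ are independent.

It follows that some real cohomology class restricts nontrivially to both separating 3-tori. Under this hypothesis, the Seiberg–Witten polynomial is the product of the relative invariants of the pieces [T2]. These invariants are $\pm(t_0-t_0^{-1})^{m-1}$ for $E(m)^\circ$ [FS, T2], and $\pm\Delta_p(t_1^2,t_2^2)$ for $M_p\times S^1$ [MT]. Hence, as in the link surgery of [FS],
$$SW_{X_m(M_p)}=\pm(t_0-t_0^{-1})^{2m-2}\,\Delta_p(t_1^2,t_2^2).$$

Since $b_+>1$, the sum of the absolute values of the coefficients is a diffeomorphism invariant. It is at least $|\Delta_p(-1,-1)|=p/2$, which is unbounded. $\square$
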